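\documentclass[pra,aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,bm}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title{Continuity of Bose-Einstein condensation in a miscible two-component field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bosons in a frustrated triangular lattice, like symmetric binary mixtures, are described near condensation by two complex fields with intra- and inter-component repulsions $V_0$ and $V_{12}$. Renormalization group calculations predict a continuous transition for $V_{12}<V_0$, but only for bare couplings that flow to a stable fixed point. Here we prove that the transition of the classical lattice field theory is continuous in the entire regime $0<V_{12}<V_0$, in three and more dimensions and at any interaction strength. The free energy is continuously differentiable, and the two condensate densities are equal and continuous in temperature and chemical potential. We first use correlation inequalities to show that a discontinuity requires spontaneous chiral order. This holds for any $V_{12}\geq0$, including the ratio $V_{12}/V_0=2$ of the triangular lattice. We then construct a loop representation in which the chiral order is the drift of infinite paths, and show that this drift vanishes for $V_{12}<V_0$. For repulsive interactions, first-order condensation is therefore confined to $V_{12}\geq V_0$.
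\end{abstract}

\maketitle

\section{Introduction}

Bose-Einstein condensation of a dilute gas \cite{Anderson,Davis} is the standard example of a continuous transition that breaks a $U(1)$ symmetry. Optical lattices make it possible to ask how this picture changes if the dispersion has several minima. In a shaken triangular lattice the tunneling can be given a frustrating sign, which produces two degenerate minima. An imbalance of their populations is a chiral order, and breaks an additional $\mathbb{Z}_2$ symmetry \cite{Struck}.

Janzen, Huang and Mathey \cite{JHM} described this system by two complex fields with an intra-component repulsion $V_0$ and an inter-component repulsion $V_{12}$. From a one-loop renormalization group (RG) calculation in the classical field limit, they concluded that the ratio of these couplings decides the order of the transition. For $V_{12}>V_0$, which includes the bare value $V_{12}=2V_0$, the flow runs away and suggests a first-order transition into a chiral condensate. For $0<V_{12}<V_0$ they found a continuous transition, governed by the Heisenberg fixed point, at which both components condense.

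Both regimes have been studied beyond one loop. For $V_{12}>V_0$ the theory is the $O(2)\times O(2)$ model of frustrated magnets, where the conformal bootstrap \cite{Reehorst} and recent functional calculations \cite{FDR} favor a first-order transition. For $V_{12}<V_0$, Ceccarelli {\it et al.} \cite{Ceccarelli} pointed out that the Heisenberg fixed point is unstable at higher orders, and that the stable fixed point describes two decoupled XY models. Their quantum Monte Carlo simulations support this. The same theory also describes symmetric Bose mixtures. There, Popov theory predicts that a miscible mixture can separate into polarized domains when it is heated \cite{Ota}, whereas path-integral simulations found no such transition \cite{Spada}.

These methods cannot exclude a first-order transition for general couplings. A stable fixed point controls only the bare couplings that it attracts, and there are models with a continuous symmetry whose transition is discontinuous although such a fixed point exists \cite{vES}. Continuity has been proven for the Ising model and for the real $\phi^4$ model \cite{ADS,Raoufi,GPPS}. We know of no such result for the present theory.

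In this paper we prove that the classical field theory of Ref.~\cite{JHM}, with a lattice cutoff, has no first-order transition for any $0<V_{12}<V_0$. No expansion in the couplings or in the dimension is involved. For $V_{12}>V_0$ we do not determine the order of the transition, but we prove that a discontinuity can occur only where the chiral symmetry is broken.

The proof has two parts. The first compares two copies of the system. It builds on the ordering of amplitudes in Refs.~\cite{Dunlop,KPV,CC} and on an inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP}. The second uses loops that are related to those of quantum spin systems \cite{Toth,AN,Ueltschi} and of the XY model \cite{vEL}. The idea of reconnecting infinite objects in order to contradict an ergodic theorem comes from percolation and random surfaces \cite{BK,LS,Sheffield}.

We define the model and state the results in Sec.~\ref{model}. Sections~\ref{ineq} and \ref{loops} contain the two parts of the proof, followed by the phase diagram, and Sec.~\ref{conc} gives our conclusions. Two calculations are deferred to the Appendices.

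\section{Effective field theory}\label{model}

We place two complex fields $\phi_1,\phi_2$ on a periodic cubic lattice of even side $L$ in $d\geq3$ dimensions. We write $\rho_j=|\phi_j|^2$ and $\rho=\rho_1+\rho_2$. The Landau functional of Ref.~\cite{JHM} becomes
\begin{align}
F&=\sum_{x}\Big[\sum_{j,\alpha}t_\alpha|\phi_j(x+e_\alpha)-\phi_j(x)|^2-\mu\rho(x)+V(x)\Big],\label{F}\\
V&=\frac{V_0}{2}(\rho_1^2+\rho_2^2)+V_{12}\,\rho_1\rho_2 .
\end{align}
The hoppings $t_\alpha>0$ along the $d$ axes are arbitrary and play the role of the inverse masses. We assume $V_0>0$ and $V_{12}\geq0$ throughout, and set $k_B=1$. The weight of a configuration is $e^{-F/T}$, and $f(T,\mu)$ is the free energy per site for $L\to\infty$. The correlation function and the condensate density are
\begin{equation}
G_j(x)=\av{\phi_j^*(0)\phi_j(x)},\qquad
n_{0,j}=\Big\langle\Big|L^{-d}\sum_x\phi_j(x)\Big|^2\Big\rangle .
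\end{equation}

To probe broken symmetries, we allow separate chemical potentials $\mu_j$ and source terms $-2h_j\Re\phi_j$ with $h_j\geq0$. With $\mu_{1,2}=\mu\pm\eta$ and $h_j=0$, the spontaneous chiral order is the population imbalance
\begin{equation}
\kappa(T,\mu)=-\frac{\partial f}{\partial\eta}\Big|_{\eta=0^+}\geq0 .
\end{equation}
Finally, let
\begin{equation}
I=\int\frac{d^dk}{(2\pi)^d}\frac{1}{\varepsilon(k)},\qquad
\varepsilon(k)=2\sum_\alpha t_\alpha(1-\cos k_\alpha).
\end{equation}
Our main result is the following.

\medskip\noindent{\bf Theorem.} {\it Let $0<V_{12}<V_0$. Then the following holds for all $T>0$ and all real $\mu$.

(a) The free energy $f(T,\mu)$ is continuously differentiable. There is no latent heat and no density jump.

(b) As $L\to\infty$, $G_j(x)$ and $n_{0,j}$ converge to limits $G(x)$ and $n_0$ that do not depend on $j$ and are continuous in $(T,\mu)$. The limits are unchanged if sources $h_j$ and offsets $\mu_j-\mu$ are sent to zero together with, or after, the limit $L\to\infty$.

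(c) $n_0=0$ for $\mu\leq0$, and $n_0\geq\mu/(2V_0+V_{12})-TI$. Hence there is a condensation transition at every temperature, and $n_0$ goes to zero continuously on the whole boundary of the condensed region.}
\medskip

We obtain it from two propositions.

\medskip\noindent{\bf Proposition 1.} {\it For any $V_{12}\geq0$, the discontinuity of the density $-\partial f/\partial\mu$ at $(T,\mu)$ is at most $2\kappa(T,\mu)$. If $\kappa(T,\mu)=0$, then $f$ is differentiable at $(T,\mu)$. In that case $G_j(x)$ and $n_{0,j}$ converge along every sequence in which $L\to\infty$ and the parameters approach this point, and the limits depend neither on $j$ nor on the sequence.}

\medskip\noindent{\bf Proposition 2.} {\it If $0\leq V_{12}<V_0$, then $\kappa(T,\mu)=0$ for all $T$ and $\mu$.}
\medskip

For the proofs we rescale $\phi\to T^{1/4}\phi$, which removes the temperature from the quartic terms. It is convenient to embed $F/T$ in the family of actions
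\begin{equation}\label{S}
S=\sum_xV(x)-\sum_{x,j}\Big[\sum_v2J_j(v)\Re\phi_j^*(x)\phi_j(x+v)+2h_j\Re\phi_j(x)+\tilde\mu_j\rho_j(x)\Big].
\end{equation}
Here $v$ runs over a finite set of nonzero displacements that contains the $e_\alpha$, and $J_j(v)\geq0$. We collect $J_j(v)$, $h_j$ and $\tilde\mu_j$ in a vector $q$. The model (\ref{F}) is the point $q_0$ with
\begin{equation}
J_j(e_\alpha)=t_\alpha/\sqrt T,\qquad \tilde\mu_j=\tilde\mu\equiv\Big(\mu-2\sum_\alpha t_\alpha\Big)\Big/\sqrt T,
\end{equation}
and all other entries zero. We use three standard facts. They remain valid if further quadratic on-site terms are added.

(i) The pressures $p_L(q)=L^{-d}\ln\int e^{-S}$ are convex and converge to a finite limit $p(q)$ \cite{LP}. By convexity the convergence is locally uniform. The free energy is $f=-T[p(q_0)+\ln T]$.

(ii) All moments of the fields are bounded, uniformly in $L$ and locally uniformly in $q$. Indeed, integration by parts at one site, H\"older's inequality and translation invariance give
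\begin{equation}
(k+2)\av{\rho^k}=\Big\langle\rho^k\sum_j\phi_j^*\frac{\partial S}{\partial\phi_j^*}\Big\rangle
\geq\frac{V_0}{2}\av{\rho^{k+2}}-\mathrm{const}\,\big(1+\av{\rho^{k+1}}\big).
\end{equation}

(iii) For nearest-neighbor hopping the measure is reflection positive. In the units of Eq.~(\ref{F}), the infrared bound \cite{FSS} for the normalized Fourier components reads
\begin{equation}\label{IR}
\av{|\hat\phi_j(k)|^2}\leq T/\varepsilon(k),\qquad k\neq0 .
\end{equation}
The chessboard estimate \cite{FILS} states that, for an on-site function $Y$ and a set $\Gamma$ of sites,
\begin{equation}\label{chess}
\big\langle e^{\sum_{x\in\Gamma}Y(x)}\big\rangle\leq\big\langle e^{\sum_{x}Y(x)}\big\rangle^{|\Gamma|/L^d}.
\end{equation}

\section{Correlation inequality approach}\label{ineq}

In this section we prove Proposition 1. We write $\phi_j=r_je^{i\theta_j}$. At fixed amplitudes, the phases $\theta_1$ and $\theta_2$ form two independent XY ferromagnets, with couplings $2J_j(v)r_j(x)r_j(x+v)$ and fields $2h_jr_j(x)$. For an integer vector $a$ on the lattice, let $C_a$ be the expectation of $\cos(a\cdot\theta_1)$ at fixed amplitudes. By Ginibre's inequalities \cite{Ginibre}, $C_a$ is nonnegative and nondecreasing in all couplings and fields. The same holds for component 2.

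We write $q'\succeq q$ if all parameters of component 1 are at least as large in $q'$ as in $q$, and all parameters of component 2 are at most as large. Consider the probability density of the amplitudes in the variables $(r_1,-r_2)$. The derivative of the logarithm of the XY partition function with respect to $r_1(x)$ is a sum of correlations $C_a$, with coefficients that are nonnegative and nondecreasing in $r_1$, $J_1$ and $h_1$. The two components are coupled only by $-V_{12}r_1^2r_2^2$. Therefore all mixed second derivatives of the logarithm of the density are nonnegative. For $q'\succeq q$, the ratio of the two densities is moreover nondecreasing. Under these two conditions, the Holley-Preston theorem \cite{Preston} provides a joint distribution of the two amplitude fields in which
\begin{equation}\label{order}
r_1'\geq r_1,\qquad r_2'\leq r_2
\end{equation}
at every site. In this joint distribution, $\Delta_a=C_a'-C_a\geq0$ by Ginibre's inequalities.

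Now fix sizes $L_n\to\infty$, and let $q_n$ and $\tilde q_n$ be any two sequences that converge to $q_0$. By taking maxima for component 1 and minima for component 2, we find $q_n'\to q_0$ that dominates $q_n$, $\tilde q_n$ and their images under the exchange of the components. By Eq.~(\ref{order}), the densities $\av{\rho_j}$ of both sequences lie in the interval from $\av{\rho_2}'$ to $\av{\rho_1}'$. By convexity and (i), the length of this interval satisfies
\begin{equation}\label{width}
\limsup_n\,\av{\rho_1-\rho_2}'\leq\kappa/\sqrt T .
\end{equation}
The factor $\sqrt T$ is the rescaling of all densities.

Every one-sided derivative of $p$ at $q_0$, in a direction that keeps $J$ and $h$ nonnegative, is the limit of finite-volume derivatives along a suitable sequence $q_n$. To see this, approach $q_0$ from the given side through points of differentiability, slowly enough compared to $L_n$. Taking $q_n$ and $\tilde q_n$ to realize the two one-sided derivatives in $\tilde\mu$, we obtain the bound $2\kappa$ on the density jump.

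From here on let $\kappa=0$. Equations~(\ref{order}) and (\ref{width}) show that $\rho_j'-\rho_j\to0$ in the mean. By (ii), the same is true for every polynomial of the amplitudes at fixed sites. In particular,
\begin{equation}\label{GG}
G_1'(x)-G_1(x)=\E\big[r_1(0)r_1(x)\,\Delta_{\delta_0-\delta_x}\big]+o(1),
\end{equation}
where $\delta_x$ is the unit vector at site $x$. Integration by parts gives the virial identity
\begin{equation}
\sum_v2J_1(v)G_1(v)+h_1\av{\Re\phi_1}=\av{V_0\rho_1^2+V_{12}\rho_1\rho_2-\tilde\mu_1\rho_1}-1 .
\end{equation}
Its right-hand side contains only amplitudes, so it agrees for the two systems up to $o(1)$. Since all $\Delta_a\geq0$, we conclude that $G_1'(e_\alpha)-G_1(e_\alpha)\to0$ for each $\alpha$.

The conditional density of $\phi_1(x)$ is bounded in terms of finitely many other fields, whose moments are bounded. Hence the probability of $r_1(x)<r$ tends to zero with $r$, uniformly in $n$. Equation~(\ref{GG}) then shows that $\Delta_b\to0$ in probability for every nearest-neighbor pair $b=\delta_x-\delta_y$.

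To pass to larger distances we use the inequality
\begin{equation}\label{prop}
C_b\,\Delta_{a+b}\leq8\sqrt{\Delta_a}+2\Delta_b ,
\end{equation}
which is derived in Appendix~\ref{appB}. For a nearest-neighbor pair, $C_b$ is at least the correlation of that bond in isolation, and is therefore bounded away from zero in probability. Induction along a lattice path gives $\Delta_{\delta_0-\delta_x}\to0$ in probability for every $x$. By Eq.~(\ref{GG}), $G_1'(x)-G_1(x)\to0$.

The same argument applies to $\tilde q_n$, so $G_1(x)$ has the same asymptotics along $q_n$ and $\tilde q_n$. We now include $x$ among the displacements $v$, and let $\tilde q_n$ realize the right derivative of $p$ with respect to $J_1(x)$, or with respect to $\tilde\mu_1$ for $x=0$. This shows that $G_1(x)$ converges to a limit $G(x)$ that is determined by $p$, and thus independent of $L_n$ and $q_n$. By the exchange symmetry, $G_2(x)$ has the same limit. It also shows that the left and right derivatives of $p$ with respect to $\tilde\mu_j$ and $J_j(e_\alpha)$ agree. A convex function whose partial derivatives exist is differentiable, so $f$ is differentiable at $(T,\mu)$.

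It remains to treat the condensate, for which we return to the model (\ref{F}) with sources and offsets. Let $\Gamma$ be a cube, and let $w_\Gamma(k)=|\Gamma|^{-1}\sum_{x\in\Gamma}e^{ikx}$. Separating the mode $k=0$ and using Eq.~(\ref{IR}), we have
\begin{equation}
0\leq\frac{1}{|\Gamma|^2}\sum_{x,y\in\Gamma}G_j(x-y)-n_{0,j}\leq\frac{T}{L^d}\sum_{k\neq0}\frac{|w_\Gamma(k)|^2}{\varepsilon(k)} .
\end{equation}
For $d\geq3$ the right-hand side vanishes if first $L\to\infty$ and then $\Gamma$ grows. Therefore $n_{0,j}$ converges along every sequence to
\begin{equation}
n_0=\lim_{\Gamma}\frac{1}{|\Gamma|^2}\sum_{x,y\in\Gamma}G(x-y).
\end{equation}
This proves Proposition 1.

\section{Loop approach}\label{loops}

\subsection{Loop representation}

We turn to Proposition 2, and assume $V_{12}<V_0$. We regard $\phi=(\phi_1,\phi_2)$ as a spinor and define the pseudospin $\bm s=\phi^\dagger\bm\sigma\phi$, with $\bm\sigma$ the Pauli matrices. Then $s^z=\rho_1-\rho_2$ and $s^x+is^y=2\phi_1^*\phi_2$. We add the term $-\sum_x\bm B\cdot\bm s(x)$ to the action at $q_0$, and denote the pressure by $P(\bm B)$. We will use fields
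\begin{equation}
\bm B=\eta\,\bm u,\qquad \bm u=(\lambda,0,1),\qquad 0<\lambda<1,\quad \eta>0 .
\end{equation}
For these, the weight can be written as
\begin{equation}\label{split}
e^{-S}=\prod_{(x,y)}e^{J_{xy}\phi^\dagger(y)\phi(x)}\prod_xe^{\phi^\dagger\phi}\;e^{\eta\,\phi^\dagger A\phi}\;e^{-W},
\qquad A=\begin{pmatrix}3&\lambda\\ \lambda&1\end{pmatrix}.
\end{equation}
The first product runs over directed nearest-neighbor bonds, $J_{xy}>0$ is the hopping on the bond, and $W=V-(\tilde\mu-1-2\eta)\rho$.

We expand the first three exponentials. Their factors are represented by directed lines, which we call bond lines, plain rings and marked rings, respectively. A ring starts and ends at the same site. If there are $n$ lines of one kind at one position, they are labelled $1,\dots,n$ and carry the weight $J_{xy}^n/n!$, $1/n!$ or $\eta^n/n!$. Each line has a tail, which stands for $\phi_j$, and a head, which stands for $\phi_j^*$. We give each of these two halves the color $c=+1$ for $j=1$ and $c=-1$ for $j=2$. The halves of an unmarked line have the same color. A marked ring carries the entry of $A$ that belongs to its two colors.

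The integral at a site vanishes unless there are as many heads as tails, say $n$ of each. We now pair up these $2n$ halves. A pair of a head and a tail must have equal colors. A pair of two heads or two tails, which we call a turn, must have opposite colors. Let $i$ be the number of head-head pairs, which equals the number of tail-tail pairs. We show in Appendix~\ref{appA} that the integral at the site equals
\begin{equation}\label{vertex}
\sum_{\text{allowed pairings}}g(n,i),\qquad\text{with}\quad g(n,i)>0\quad\text{for all}\quad 0\leq i\leq n/2 .
\end{equation}
The weights $g$ do not depend on the colors and are continuous in $\eta$. Their positivity is the only place where $V_{12}<V_0$ enters. We obtain a probability measure on configurations of lines, pairings and colors, with expectation $\E$. The pairings join the lines into loops.

When we travel along a loop, let $\tau=+1$ on lines traversed from tail to head, and $\tau=-1$ otherwise. A turn reverses both $c$ and $\tau$. The product $\zeta=c\tau$ can therefore change only at a marked ring. Summing over the colors inside an arc, that is, a stretch of a loop, gives a $2\times2$ matrix $M$ indexed by the values of $\zeta$ at its two ends. The color sum of a closed loop is the trace of this matrix. There are two cases:
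\begin{equation}\label{arcs}
M=\bm 1\ \ \text{for an unmarked arc},\qquad
0<\max M\leq Q\min M\ \ \text{for a marked arc}.
\end{equation}
The maximum and minimum refer to the four entries, and $Q=(3/\lambda)^2$. Indeed, a marked arc gives a product of matrices $A$ and $\sigma_xA\sigma_x$, and the indices of $M$ enter only through the first and the last factor. The bound depends neither on $\eta$ nor on the length of the arc.

Observables are obtained by differentiating with respect to the line weights. The factorial moments of the line numbers are moments of the fields, and are bounded by (ii). The mean number of marked rings per site is $O(\eta)$. If $K_x$ is the sum of the colors of the plain rings at $x$, then
\begin{equation}\label{K}
\E K_x=\av{s^z(x)},\qquad \E K_xK_y=\av{s^z(x)s^z(y)}+\delta_{xy}\av{\rho}.
\end{equation}
More generally, inserting $\phi^\dagger O\phi$ at $x$ amounts to choosing one plain ring at $x$ and letting it carry the matrix $O$. The expectation value is the mean of the ratio of the new to the old color sum, summed over the choices of the ring. The same rule applies to insertions at two different sites.

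\subsection{Infinite paths}

We suppose that $\kappa>0$ and derive a contradiction in four steps.

{\it Step 1: a polarized state.} Let $\mathcal K$ be the set of vectors $\bm m$ with $\bm m\cdot\bm B\leq P(\bm B)-P(0)$ for all $\bm B$. It is compact, convex and invariant under rotations about the $z$ axis, and $\max_{\mathcal K}m_z=\kappa/\sqrt T>0$. Any maximizer of $\bm u\cdot\bm m$ over $\mathcal K$ has $m_y=0$, and has $m_z>0$ if $\lambda$ is small. A planar convex set has at most countably many edges, so we can fix a small $\lambda$ for which the maximizer is unique. We call it $\bm m^*=(m_x^*,0,m_z^*)$.

We let $\eta_n\to0$ and $L_n\to\infty$, with $L_n$ so large that $\liminf\bm u\cdot\av{\bm s}\geq\bm u\cdot\bm m^*$. This is possible by (i), because $\bm u\cdot\av{\bm s}$ is at least the difference quotient of the finite-volume pressure between $0$ and $\eta_n\bm u$. By the moment bounds, both the field measures and the line measures converge along a subsequence, together with their moments. We denote the limits by $\av{\cdot}_\infty$ and by $\Prob_\infty$, $\E_\infty$. They are translation invariant. Under $\Prob_\infty$ there are no marks, and the lines form finite loops and doubly infinite paths.

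The chessboard estimate (\ref{chess}) gives
\begin{equation}
\big\langle e^{\sum_{x\in\Gamma}\bm B\cdot\bm s(x)}\big\rangle_\infty\leq e^{|\Gamma|[P(\bm B)-P(0)]}.
\end{equation}
By Chebyshev's inequality, the spatial average $\bar{\bm s}$, which exists by the ergodic theorem, lies in $\mathcal K$ almost surely. Since $\bm u\cdot\av{\bar{\bm s}}_\infty\geq\bm u\cdot\bm m^*$, it follows that $\bar{\bm s}=\bm m^*$ almost surely. Equation~(\ref{K}) then shows that the spatial average of $K_x$ equals $m_z^*>0$ almost surely as well.

{\it Step 2: two infinite paths.} Remove a plain ring from its loop, and let $M$ be the matrix of the remaining arc. Inserting $s^x$ or $s^z$ on this ring multiplies the color sum by
\begin{equation}
\frac{M_{+-}+M_{-+}}{\mathrm{tr}\,M}\qquad\text{or}\qquad\pm\frac{M_{++}-M_{--}}{\mathrm{tr}\,M},
\end{equation}
respectively. Both ratios vanish on unmarked loops. On marked loops, the first is at least $1/Q$ and the second has modulus at most $1$. Hence $m_x^*\geq m_z^*/Q>0$.

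The operator $s^+=\phi_1^*\phi_2$ thus has the spatial average $m_x^*/2>0$. Consequently there is a site $x\neq0$ with $\av{s^+(0)s^+(x)}_\infty>0$. A ring that carries $s^+$ changes $\zeta$ from $-1$ to $+1$, in whichever direction it is traversed. Remove two such rings, at $0$ and at $x$, from their loop or loops. Two arcs remain, and each has to change $\zeta$ back. By Eq.~(\ref{arcs}), the ratio of the color sums is at most $Q^2$, and it vanishes unless both arcs are marked.

Fix a number $N$. If both arcs are marked, then either both have more than $N$ lines, or there is a mark within distance $N+|x|$ of the origin. The second case contributes nothing for $\eta_n\to0$, and the first is a local event. Letting $n\to\infty$ and then $N\to\infty$, we find
\begin{equation}
0<\av{s^+(0)s^+(x)}_\infty\leq Q^2\,\E_\infty\#\{\text{pairs of plain rings at $0$ and $x$ on different infinite paths}\}.
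\end{equation}
The translation-invariant event $\mathcal E$ that there are at least two infinite paths therefore has positive probability.

{\it Step 3: reconnection.} We consider configurations with the colors summed out. Fix a finite set $\Gamma$ and a pattern of lines and pairings at its sites. Modify this pattern in a prescribed way, by adding bond lines within $\Gamma$ and changing pairings. We claim that the weight is multiplied by at least a constant $c_0>0$ that is independent of $n$ and of the rest of the configuration.

The line weights and the factors $g$ change by positive local factors. To bound the color sum, cut all pairs in $\Gamma$. This produces a number of arcs that is fixed by the pattern, and the added lines only contribute identity matrices. However the arcs are joined, the color sum is at most the product of the sums of the entries of their matrices. It is at least the product of their smaller diagonal entries, because constant $\zeta$ on each loop is always allowed. By Eq.~(\ref{arcs}), these two bounds differ by at most a factor $4Q$ per arc. This proves the claim.

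The modification is injective. The probability of the image of a local event is thus at least $c_0$ times the probability of that event. This inequality passes to $\Prob_\infty$ and extends to all events. The modification therefore maps events of positive probability to events of positive probability.

{\it Step 4: the drift.} We call a line together with a direction of travel a step. The map from a step to the next one is a bijection that commutes with translations. For translation-invariant functions $Y$ of a configuration and one of its steps, we define
\begin{equation}
\mathcal M(Y)=\E_\infty\sum_{\text{steps starting at }0}Y .
\end{equation}
This is a finite measure, and by translation invariance of $\Prob_\infty$ it is preserved by the map to the next step. Let $\chi=\tau$ for steps on plain rings, and $\chi=0$ otherwise. By Birkhoff's theorem, the forward and the backward averages of $\chi$ along a path almost surely exist and have the same value $D$.

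We define the drift of an end of an infinite path as the average of $\chi$ when travelling out to that end. Reversing the direction of travel reverses $\chi$. Therefore, almost surely,
\begin{equation}\label{ends}
\text{the two ends of every infinite path have opposite drifts.}
\end{equation}

Suppose that, with positive probability, there is an infinite path whose ends have the drifts $\pm D\neq0$, together with a second infinite path with drifts $\pm D'$. There are only countably many local patterns. We may thus assume that the first path passes through a given pair at a site $x$, that the second passes through a given pair at a site $y\neq x$, and that the pattern along a fixed self-avoiding lattice path from $x$ to $y$ is given.

On each bond of this lattice path we add one line in each direction, and we join the new lines into two strands from $x$ to $y$. Then we open the two given pairs, and attach the two halves at $x$ and the two halves at $y$ to the strands. Any way of doing so is allowed, because $g(n,i)>0$ for every number of turns. We can therefore connect the end with drift $D$ either to the end with drift $D'$ or to the end with drift $-D'$. At least one of the sums $D\pm D'$ is nonzero. By Step 3, one of these modifications violates Eq.~(\ref{ends}) with positive probability. We conclude that on $\mathcal E$ all infinite paths have zero drift.

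We finally compute $\E_\infty[1_{\mathcal E}K_0]$ in two ways. Since $\mathcal E$ is translation invariant, Steps 1 and 2 give
\begin{equation}\label{one}
\E_\infty[1_{\mathcal E}K_0]=m_z^*\,\Prob_\infty(\mathcal E)>0 .
\end{equation}
On the other hand, each plain ring gives two steps, and $\zeta\chi=c$ on both. In the absence of marks, $\zeta$ is constant along paths and loops. Hence
\begin{equation}
\E_\infty[1_{\mathcal E}K_0]=\tfrac12\mathcal M(1_{\mathcal E}\,\zeta\chi)=\tfrac12\mathcal M(1_{\mathcal E}\,\zeta D).
\end{equation}
Infinite paths do not contribute, because $D=0$ on $\mathcal E$. Finite loops do not contribute either. Reversing all colors of an unmarked finite loop is a local operation that preserves the weight, $\mathcal E$ and $D$, and it reverses $\zeta$. The expectation therefore vanishes, in contradiction to Eq.~(\ref{one}). This proves Proposition 2.

\subsection{Phase diagram}

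For $0<V_{12}<V_0$, Proposition 1 now applies at every point. A differentiable convex function is continuously differentiable, which gives part (a) of the Theorem. Convergence to the same limit along every sequence of sizes and parameters implies continuity of the limit, which gives part (b).

Part (c) follows by standard arguments. We use the variables of Eq.~(\ref{F}), and let $\bar\partial=\sum_x\partial/\partial\phi_1^*(x)$ and $\partial$ be its conjugate. The gradient term is annihilated by both. Integration by parts yields
\begin{equation}
0\leq T^{-1}\av{|\bar\partial F|^2}=\av{\partial\bar\partial F}=L^d\big[-\mu+(2V_0+V_{12})\av{\rho_1}\big].
\end{equation}
By Eq.~(\ref{IR}), the modes $k\neq0$ contribute at most $TI$ to $\av{\rho_1}$ for $L\to\infty$. This is the lower bound on $n_0$. Similarly, with $\Phi=\sum_x\phi_1(x)$,
\begin{equation}
TL^d=\av{\Phi^*\bar\partial F}=-\mu\av{|\Phi|^2}+\sum_x\big\langle\Phi^*\,[(V_0\rho_1+V_{12}\rho_2)\phi_1](x)\big\rangle .
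\end{equation}
The last sum is nonnegative because $C_a\geq0$. Thus $n_0=0$ for $\mu<0$, and by continuity also for $\mu=0$. This completes the proof of the Theorem.

The resulting picture is as follows. For $0<V_{12}<V_0$, condensation sets in at a chemical potential
\begin{equation}
0\leq\mu_c(T)\leq(2V_0+V_{12})\,T I ,
\end{equation}
where the upper bound is the Hartree-Fock line. The two components condense together, and $n_0(T,\mu_c)=0$. There is no chiral phase, condensed or not, and no first-order line inside either the thermal or the condensed region. In particular, the polarized domains of Ref.~\cite{Ota} do not occur in this field theory, however close $V_{12}$ is to $V_0$.

For $V_{12}\geq V_0$ only Proposition 1 applies. If the transition at the bare ratio $V_{12}/V_0=2$ has a latent heat or a condensate jump, as predicted in Ref.~\cite{JHM}, then a chiral state must be among the coexisting phases. Its population imbalance must be at least half the density jump.

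The miscible regime can also be reached on the triangular lattice. For an interaction with Fourier transform $\hat U$, the projection onto the two minima $\bm k_{1,2}$ gives $V_0\propto\hat U(0)$ and $V_{12}\propto\hat U(0)+\hat U(\bm k_1-\bm k_2)$. With an on-site repulsion $U$ and a nearest-neighbor repulsion $U'$, the bare ratio is $(2U+3U')/(U+6U')$. It falls below $1$ for $3U'>U$.

\section{Conclusions}\label{conc}

We have studied the order of the condensation transition in the $U(1)\times U(1)\times\mathbb{Z}_2$ field theory of bosons with two dispersion minima. We have proven that it is continuous for all $0<V_{12}<V_0$. The entropy, the density and the condensate density are continuous throughout the plane of temperature and chemical potential. This establishes the order of the transition that Ref.~\cite{JHM} predicted for this regime. It also removes the restriction, inherent in RG arguments, to bare couplings in the basin of a fixed point.

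Two mechanisms are responsible. The repulsion between the components ties every thermodynamic discontinuity to a breaking of the exchange symmetry. For $V_{12}<V_0$, the infinite paths that would carry this order can be reconnected in either orientation, so that they cannot sustain it.

The result concerns the classical field theory with a lattice cutoff, and not the underlying quantum Hamiltonian. It does not determine critical exponents, and it does not show that $n_0$ is monotonic in $\mu$. For $V_{12}\geq V_0$ it gives a necessary condition for a first-order transition, but leaves the order open. Experimentally, it suggests looking for first-order condensation only on that side of the threshold, for instance in a symmetric mixture with a tunable inter-species interaction.

\appendix

\section{Derivation of the vertex weights}\label{appA}

In this Appendix we prove Eq.~(\ref{vertex}). The phase integrals at a site vanish unless the heads and the tails have the same numbers $k_1$ and $k_2$ of the two colors. If the numbers differ, there is no allowed pairing either, since every turn uses one half of each color. Otherwise the integral is
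\begin{equation}
w(k_1,k_2)=\pi^2\int_0^\infty\!\!\int_0^\infty\rho_1^{k_1}\rho_2^{k_2}\,e^{-W}d\rho_1d\rho_2 ,\qquad n=k_1+k_2 .
\end{equation}

Let $(k)_i=k(k-1)\cdots(k-i+1)$ and $y_i=(k_1)_i(k_2)_i$. There are $y_i/i!$ ways to form $i$ turns among the tails, and as many among the heads. The remaining halves can be paired in $(k_1-i)!\,(k_2-i)!$ ways. The number of allowed pairings with given $i$ is therefore $k_1!\,k_2!\,y_i/(i!)^2$. We have to show that
\begin{equation}\label{goal}
\frac{w(k_1,k_2)}{k_1!\,k_2!}=\sum_{0\leq i\leq n/2}\frac{g(n,i)}{(i!)^2}\,y_i ,
\end{equation}
with positive coefficients that depend on $k_1$ and $k_2$ only through $n$.

We write $W=W_0(\rho)-\delta\,\rho_1\rho_2$, where $\delta=V_0-V_{12}>0$ and $W_0=V_0\rho^2/2-(\tilde\mu-1-2\eta)\rho$. For the isotropic part,
\begin{equation}
\pi^2\!\int\!\!\int\rho_1^{a}\rho_2^{b}e^{-W_0}d\rho_1d\rho_2=a!\,b!\,u_{a+b},\qquad
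u_k=\frac{\pi^2}{(k+1)!}\int_0^\infty\rho^{k+1}e^{-W_0}d\rho>0 .
\end{equation}
Expanding $e^{\delta\rho_1\rho_2}$, we obtain a convergent series of positive terms,
\begin{equation}
\frac{w(k_1,k_2)}{k_1!\,k_2!}=\sum_{l\geq0}\frac{\delta^l}{l!}\,u_{n+2l}\prod_{r=1}^{l}(k_1+r)(k_2+r).
\end{equation}
The identity $(k_1+r)(k_2+r)=(k_1-i)(k_2-i)+(r+i)(n+r-i)$ gives
\begin{equation}
(k_1+r)(k_2+r)\,y_i=y_{i+1}+(r+i)(n+r-i)\,y_i .
\end{equation}
The last coefficient is positive for $i\leq n/2$, and $y_i=0$ for $i>n/2$. By induction from $y_0=1$, the product over $r$ equals $\sum_ic_{l,i}(n)\,y_i$, with $c_{l,i}(n)>0$ for $0\leq i\leq\min(l,n/2)$. Equation~(\ref{goal}) therefore holds with
\begin{equation}
g(n,i)=(i!)^2\sum_{l\geq i}\frac{\delta^l}{l!}\,u_{n+2l}\,c_{l,i}(n)>0 .
\end{equation}
Taking $k_1=0,1,\dots,\lfloor n/2\rfloor$ in Eq.~(\ref{goal}) gives a triangular linear system for the $g(n,i)$. They are thus finite and continuous in $\eta$.

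\section{Propagation of phase correlations}\label{appB}

Here we derive Eq.~(\ref{prop}), a quantitative form of an argument of Ref.~\cite{MMP}. We write $c_a=\cos(a\cdot\theta)$ and consider two independent XY models with the weights $\exp(\sum_aK_ac_a)$ and $\exp(\sum_aK_a'c_a')$, where $K_a'\geq K_a\geq0$. For real $t$ we define
\begin{equation}
\psi(t)=\big\langle(c_a'-c_a)\,e^{t\,c_bc_b'}\big\rangle .
\end{equation}
The substitution $\theta=\alpha+\beta$, $\theta'=\alpha-\beta$ preserves the uniform measure on the angles, and gives
\begin{align}
c_a'-c_a&=2\sin(a\cdot\alpha)\sin(a\cdot\beta),\qquad
c_a'+c_a=2\cos(a\cdot\alpha)\cos(a\cdot\beta),\nonumber\\
e^{t\,c_bc_b'}&=e^{\frac t2\cos(2b\cdot\alpha)}\;e^{\frac t2\cos(2b\cdot\beta)} .
\end{align}
We use $K'c'+Kc=\frac12(K'+K)(c'+c)+\frac12(K'-K)(c'-c)$ and expand the weight. Every term of $\psi(t)$ is then a nonnegative multiple of the square of a real integral. Hence $\psi(t)\geq0$ for either sign of $t$.

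We have $\psi(0)=\Delta_a\leq1$, and $|\psi''|\leq2e$ for $|t|\leq1$. Taylor's formula for $\psi(-t)\geq0$ yields $\psi'(0)\leq\Delta_a/t+et$ for $0<t\leq1$. Choosing $t=\sqrt{\Delta_a}$, or letting $t\to0$ if $\Delta_a=0$, we find $\psi'(0)\leq4\sqrt{\Delta_a}$. On the other hand, $c_ac_b=(c_{a+b}+c_{a-b})/2$ implies
\begin{equation}
\psi'(0)=\tfrac12C_b\,(\Delta_{a+b}+\Delta_{a-b})-\av{c_ac_b}\,\Delta_b .
\end{equation}
Since $\Delta_{a-b}\geq0$ and $\av{c_ac_b}\leq1$, Eq.~(\ref{prop}) follows.

\end{document}
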